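\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\eps}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathbb K}
\newcommand{\I}{\mathbb I}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\sD}{\mathsf D}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\bj}{\mathbf j}
\newcommand{\bg}{\mathbf g}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bR}{\mathbf R}
\newcommand{\bS}{\mathbf S}
\newcommand{\fp}{\mathfrak p}
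\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}

\begin{document}

\title[A deterministic anharmonic chain]{Long time, large scale limit of the Wigner transform for a deterministic chain of anharmonic oscillators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider an infinite Hamiltonian chain of oscillators in thermal equilibrium, with the potential $r^2/2+\eps U(r)$ and no noise. Here $U$ is an even polynomial of degree at least six whose fourth Hermite coefficient vanishes, for instance $U(r)=r^6-15r^4$. We prove that on the space-time scale $\eps^{-2}$ the covariance of the Wigner transform converges, on every bounded time interval, to the solution of the linearized phonon Boltzmann equation. On scales that exceed the kinetic one by a slowly diverging factor, the covariance of the energy of the unpinned chain converges to the solution of the fractional heat equation $\partial_tW=-\hat c(-\partial_y^2)^{3/4}W$, with an explicit $\hat c>0$. If the chain is pinned, and the pinning is not too strong, the limit solves the ordinary heat equation.
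\end{abstract}

\maketitle

\section{Introduction}

We study the transport of energy in an infinite chain of weakly anharmonic oscillators that obeys Newton's equations, see \eqref{chain} below. According to Peierls \cite{Pe}, the energy of such a system is carried by phonons. If $\eps$ is the strength of the anharmonicity, their distribution in position and wavenumber should solve a Boltzmann equation on the space-time scale $\eps^{-2}$. On longer scales one expects the heat equation when the chain is pinned. In an unpinned chain long waves scatter rarely, and a fractional heat equation is expected instead. The surveys \cite{Sp,GLM} describe this program.

The program has been carried out for harmonic chains in which the anharmonicity is replaced by a noise conserving energy and momentum \cite{BBO}. The kinetic limit was obtained in \cite{BOS}, and the passage from the kinetic equation to
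\begin{equation}\label{intro}
\partial_tW=-\hat c(-\partial_y^2)^{3/4}W
\end{equation}
in \cite{JKO}, see also \cite{MMM}. Komorowski and St\c{e}pie\'n \cite{KS} combined the two steps into a single limit of the Wigner transform, which gives \eqref{intro} in the unpinned case and the ordinary heat equation in the pinned one. Noise of a fixed strength is treated in \cite{JKO2,BGJ}, and thermal boundaries in \cite{KO}. In these models the noise supplies the irreversibility, and the second moments solve closed equations.

For Hamiltonian dynamics the main difficulty lies in the kinetic limit. Lukkarinen and Spohn \cite{LS2} obtained the kinetic decay of the equilibrium field covariance for the lattice nonlinear Schr\"odinger equation in dimensions $d\ge4$, for short kinetic times. Deng and Hani \cite{DH} derived the wave kinetic equation from the nonlinear Schr\"odinger equation in $d\ge3$, throughout the lifespan of its solution. In one dimension the derivations of \cite{Va,VW} stop before the kinetic time. The results of \cite{LS1,MM} on anomalous transport in the Fermi--Pasta--Ulam--Tsingou (FPUT) chain take the kinetic equation as their starting point. The heat equation of \cite{CLO} concerns a harmonic chain driven by an external chaotic force.

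Here both steps are carried out for a class of Hamiltonian chains in thermal equilibrium. Theorem \ref{kinetic} gives the linearized phonon Boltzmann equation for all kinetic times. Part 1) of Theorem \ref{main} gives \eqref{intro} for unpinned chains, and part 2) gives the heat equation for pinned ones. The only randomness is that of the initial Gibbs state. We know of no earlier derivation of a fractional heat equation from the dynamics of a deterministic anharmonic chain.

The results have three limitations. First, the potential must satisfy one linear condition, a2) below, which removes the four-phonon collisions. Thus the FPUT-$\beta$ chain is not covered: for it the time integral that defines our collision frequency does not converge absolutely. Second, we treat equilibrium covariances, that is, the linear response to a perturbation of the Gibbs state. Third, the ratio of the macroscopic scale to the kinetic one has to diverge slowly, whereas with noise it can be a power of $\eps$.

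The proof has two ingredients, both formulated in the Fock space of the Gibbs measure. The first, Theorem \ref{apriori}, is an a priori estimate for the resolvent of the true dynamics. It bounds the amplitude for several excitations to meet at one point, and comes from a recursion in the number of excitations. The second, Theorem \ref{replace}, shows that recollisions are negligible in an explicit approximate solution of the resolvent equation. A flux identity then shows that this solution is small when the number of excitations is large, and the a priori estimate allows us to truncate it there. No summation of Feynman diagrams is needed.

The form of the approximate solution is borrowed from work on stochastic dynamics \cite{LQSY,CGT}, where the noise provides coercivity. In its place we use the dispersion of the harmonic chain, through smoothness in the sense of Kato \cite{Ka}. The use of equilibrium $L^2$ bounds to reach long kinetic times, and then diffusive ones, was developed for hard spheres in \cite{BGS,BGSS}. In Section \ref{sec-macro} we follow the ideas of \cite{Sp2} for the collisional invariants and of \cite{MMM,MM} for the fractional limit.

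\section{Description of the model and preliminaries}

\subsection{The anharmonic chain}

Fix $\theta\in(0,1]$. The oscillator labelled by $x\in\Z$ has position $\fq_x$ and momentum $\fp_x$. The Hamiltonian is the formal sum of the energies
$$
\mathfrak e_x:=\frac{\fp_x^2}2+V_\eps(\fr_x),\qquad \fr_x:=\fq_x-\theta\fq_{x-1},\qquad V_\eps(r):=\frac{r^2}2+\eps U(r),
$$
so the equations of motion read
\begin{equation}\label{chain}
\dot\fr_x=\fp_x-\theta\fp_{x-1},\qquad \dot\fp_x=\theta V_\eps'(\fr_{x+1})-V_\eps'(\fr_x).
\end{equation}
For $\theta=1$ this is the usual unpinned chain of FPUT type. For $\theta<1$ the chain is pinned. The dispersion relation is
$$
\om(k):=|1-\theta e^{-ik}|,\qquad k\in\T:=\R/2\pi\Z .
$$
We normalize $dk$ to have total mass one on $\T$, and write $\hat g(k)=\sum_xg_xe^{-ikx}$.

Let $c_n:=\E U^{(n)}(\mathcal Z)$, where $\mathcal Z$ is a standard Gaussian variable. Then $U=\sum_nc_nH_n/n!$, with $H_n$ the monic Hermite polynomials. We assume that
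\begin{itemize}
\item[a1)] $U$ is an even polynomial of degree $q\ge6$ with a positive leading coefficient,
\item[a2)] $c_4=0$.
\end{itemize}
The Gibbs measure $\mu_\eps$ at temperature one is the product of the laws proportional to $e^{-\mathfrak e_x}d\fr_xd\fp_x$. Other temperatures reduce to this one by scaling. For $U(r)=r^6-ar^4$, $a>0$, condition a2) then selects the temperature $a/15$.

We consider a stationary process, with law $\mu_\eps$ at each time, whose trajectories solve \eqref{chain}. Such a process is obtained as a limit of periodic chains, see also \cite{LLL}. Nothing else about the infinite dynamics will be used.

\subsection{Formulation of the main results}

The wave function is given by $\hat\psi=\om\hat\fq+i\hat\fp$, that is,
$$
\psi:=\mathfrak m*\fr+i\fp,\qquad \hat{\mathfrak m}(k):=\frac{\om(k)}{1-\theta e^{-ik}} .
$$
Let $\cS$ be the Schwartz class on $\R\times\T$. For $J\in\cS$ put $\check J(y,n):=\int_\T J(y,k)e^{ikn}dk$. The centered Wigner transform on the spatial scale $h^{-1}$ is
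\begin{equation}\label{wigner}
\cW_h(t,J):=\frac{\sqrt h}2\sum_{x,x'}\check J\Big(\frac{h(x+x')}2,x-x'\Big)
\Big(\psi_x^*(t)\psi_{x'}(t)-\E[\psi_x^*\psi_{x'}]\Big).
\end{equation}
For $J=J(y)$ we also define the energy field
$$
\mathcal E_h(t,J):=\sqrt h\sum_xJ(hx)\big(\mathfrak e_x(t)-\E\mathfrak e_x\big).
$$

\begin{thm}\label{main}
Assume a1) and a2), and consider either of the following cases.
\begin{itemize}
\item[1)] (no pinning) $\theta=1$, $\alpha:=3/2$, and $\hat c>0$ is given by \eqref{c1}.
\item[2)] (pinned case) $1/3<\theta<1$, $\alpha:=2$, and $\hat c>0$ is given by \eqref{c2}.
\end{itemize}
There exists a function $\delta_0(\eps)$, tending to $0$ with $\eps$, that has the following property. If $\delta=\delta(\eps)\to0$ and $\delta\ge\delta_0(\eps)$, then for all $t>0$ and all real $J,J'\in\cS$
\begin{equation}\label{mainlimit}
\lim_{\eps\to0+}\E\Big[\cW_{\eps^2\delta}\Big(\frac t{\eps^2\delta^\alpha},J\Big)\cW_{\eps^2\delta}(0,J')\Big]
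=\int_{\R\times\T}W(t,y)J(y,k)\,dydk,
\end{equation}
where
$$
\partial_tW=-\hat c(-\partial_y^2)^{\alpha/2}W,\qquad W(0,y)=\int_\T J'(y,k)dk .
$$
If $J$ and $J'$ do not depend on $k$, the same holds with $\mathcal E$ in place of $\cW$.
\end{thm}

This will be deduced from the kinetic limit. The collision operator $\cL$, defined in \eqref{L} below, is bounded, symmetric and nonpositive on $L^2(\T)$.

\begin{thm}\label{kinetic}
Assume a1) and a2), and let $\theta\in(0,1]$. For all real $J,J'\in\cS$, uniformly in $t$ on bounded subsets of $[0,+\infty)$,
$$
\lim_{\eps\to0+}\E\Big[\cW_{\eps^2}\Big(\frac t{\eps^2},J\Big)\cW_{\eps^2}(0,J')\Big]
=\int_{\R\times\T}\overline W(t,y,k)J(y,k)\,dydk,
$$
where
$$
\partial_t\overline W+\om'(k)\partial_y\overline W=\cL\overline W,\qquad \overline W(0)=J'.
$$
\end{thm}

\subsection{The harmonic dynamics}

Let $\I:=\Z\times\{r,p\}$, and let $x+j$ denote the translate of $j\in\I$ by $x\in\Z$. A vector $\xi\in\ell^2(\I)$ defines the observable $\sum_x(\xi^r_x\fr_x+\xi^p_x\fp_x)$. For $\eps=0$ such observables evolve by the unitary group $e^{t\sD}$, where
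$$
(\sD\xi)^r_x:=\theta\xi^p_{x-1}-\xi^p_x,\qquad (\sD\xi)^p_x:=\xi^r_x-\theta\xi^r_{x+1}.
$$
In the Fourier variable $\sD$ is a $2\times2$ matrix $\sD(k)$ with eigenvalues $\pm i\om(k)$. The operator $\sQ$, equal to $1$ on the $r$-component and to $-1$ on the $p$-component, anticommutes with $\sD$.

Let $\K:=\T\times\{-1,1\}$, with the uniform probability measure $d\ka$. For $\ka=(k,\sigma)$ put
$$
\Om(\ka):=\sigma\om(k),\qquad -\ka:=(-k,-\sigma),\qquad E_{x,t}(\ka):=e^{i(kx+t\Om(\ka))}.
$$
Diagonalizing $\sD(k)$, we identify $\ell^2(\I)$ with $L^2(\K)$ so that $\sD=i\Om$ and the basis vector $\mathsf e_x$ at $(x,r)$ becomes $e^{-ikx}$. The transpose of the multiplier $f(\ka)$ is $f(-\ka)$. A function $f$ on $\T$ is identified with the even function $f(\sigma k)$ on $\K$.

For $\theta<1$ the set $\K$ consists of two circles. For $\theta=1$ we let $\sigma$ change sign when $k$ crosses $0$, so that $\K$ is the circle $\R/4\pi\Z$ and $\Om=2\sin(k/2)$. In both cases $\Om$ is smooth on $\K$.

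Let $\cG_t(x)$ be the largest modulus of the four entries of $e^{t\sD}$ between the sites $x$ and $0$. One of these entries is
$$
G_t(x):=\int_\K E_{x,t}\,d\ka=\int_\T\cos(t\om(k))e^{ikx}dk .
$$
We write $\langle t\rangle:=2+|t|$ and use $\|\cdot\|_a$ for the norm of $\ell^a(\Z)$.

\begin{lm}\label{disp}
We have $\|\cG_t\|_2\le C$, $\|x\cG_t\|_2+\|\cG_t\|_1\le C\langle t\rangle$ and
$$
\|\cG_t\|_\infty\le C\langle t\rangle^{-1/3},\qquad \|\cG_t\|_4\le C\langle t\rangle^{-1/4}\log\langle t\rangle .
$$
\end{lm}

\begin{proof}
The first bounds hold because $e^{t\sD(k)}$ is unitary and its $k$-derivative is $O(|t|)$. The zeros of $\Om''$ are simple. This is clear for $\theta=1$. For $\theta<1$, differentiation of $\Om^2=1+\theta^2-2\theta\cos k$ gives
$$
\Om\Om'=\theta\sin k,\qquad \Om'^2+\Om\Om''=\theta\cos k,\qquad \Om\Om'''+3\Om'\Om''=-\Om\Om',
$$
so $\Om''=\Om'''=0$ would force $\sin k=\cos k=0$.

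Each entry of $e^{t\sD}$ is an integral of $E_{x,t}$ against a function of bounded variation. For $t\ge2$ split $\K$ into the sets where $|\Om''|$ is of order $2^{-i}\ge t^{-1/3}$ and a remaining set of measure $O(t^{-1/3})$. By van der Corput's lemma the $i$-th piece of the integral is $O((2^i/t)^{1/2})$. By Parseval's identity its squared $\ell^2$ norm is $O(2^{-i})$. The remaining piece obeys the same bounds with $2^i=t^{1/3}$. Hence each of the $O(\log t)$ pieces has $\ell^4$ norm $O(t^{-1/4})$, and the lemma follows by summation.
\end{proof}

\subsection{The collision operator}

From now on $s$ ranges over the odd integers with $5\le s\le q-1$. For $\chi\in L^2(\K)$ put $\chi_t(x):=\int\chi E_{x,t}d\ka$, and define
\begin{align}
\rho(\ka)&:=\frac12\sum_s\frac{c_{s+1}^2}{s!}\int_\R\sum_xG_t(x)^s\,\overline{E_{x,t}(\ka)}\,dt,\label{rho}\\
K\chi(\ka)&:=\frac12\sum_s\frac{s\,c_{s+1}^2}{s!}\int_\R\sum_xG_t(x)^{s-1}\chi_t(x)\,\overline{E_{x,t}(\ka)}\,dt .\nonumber
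\end{align}
By Lemma \ref{disp},
\begin{equation}\label{43}
\|G_t\|_s^s+\|G_t\|_\infty^{s-1}\le C\langle t\rangle^{-4/3}\log^4\langle t\rangle .
\end{equation}
Thus $\rho$ is continuous. It is even in $k$ and independent of $\sigma$. Multiplication by $G_t^{s-1}$ is compact on $\ell^2(\Z)$, so $K$ is a norm convergent integral of compact operators, and is compact. It is real and symmetric, and it preserves the odd functions. We set
\begin{equation}\label{L}
\cL f:=-\Om(\rho-K)(\Om f),\qquad f\in L^2(\T).
\end{equation}

Insert the factor $e^{-\eta|t|}$ in the time integrals, write each $G_t$ as an integral over $\K$, and symmetrize. For odd $\chi$ this gives
\begin{equation}\label{form}
\langle\chi,(\rho-K)\chi\rangle=\lim_{\eta\to0+}\sum_{n=6,8,\dots,q}\frac{c_n^2}{n!}\,
\mathcal I^n_\eta\Big(\big|\chi(\ka_1)+\dots+\chi(\ka_n)\big|^2\Big),
\end{equation}
where, with the uniform probability measure on the constraint set,
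$$
\mathcal I^n_\eta(F):=\int_{k_1+\dots+k_n=0}\frac{\eta\,F(\ka_1,\dots,\ka_n)}{\eta^2+(\Om(\ka_1)+\dots+\Om(\ka_n))^2}.
$$
So $\cL$ is the collision operator for $n$-phonon processes, $n\ge6$, linearized at equilibrium. In particular $\cL\le0$ and $\cL1=0$.

\subsection{Evolution in the Fock space}

Let $\pi_n$ be the orthonormal polynomials, with positive leading coefficients, of the law of $\fr_0$. Define $b\pi_n:=\sqrt n\,\pi_{n-1}$, and put $y_s:=c_{s+1}/s!$.

\begin{lm}\label{derivative}
There are numbers $\varsigma_\eps\to1$ such that $d/dr=\varsigma_\eps(b+\eps Y+\eps^2Y')$, where
$$
Y=\sum_sy_sb^s+\sum_{1\le i<i',\ 5\le i+i'<q}y_{i,i'}(b^*)^ib^{i'}
$$
has real coefficients independent of $\eps$. The matrix elements $Y'_{n',n}$ vanish unless $n-n'\in\{1,3,\dots,q-1\}$. They are bounded by $Cn^C$ uniformly in small $\eps$, and $Y'_{0,1}=0$.
\end{lm}

\begin{proof}
Let $X$ be the matrix of multiplication by $r$, so that $r\pi_n=a_{n+1}\pi_{n+1}+a_n\pi_{n-1}$. Integration by parts gives $\E[rV_\eps'\pi_n^2]=2n+1$. As $rU'(r)$ is bounded below, $a_n^2\le Cn$.

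The matrix of $\partial:=d/dr$ is strictly upper triangular and $\partial+\partial^*=V'_\eps(X)$. Hence $\partial$ is the strictly upper triangular part of $X+\eps U'(X)$. Comparison of leading coefficients gives $\partial_{n-1,n}=n/a_n$. Therefore $n=a_n^2+\eps a_nU'(X)_{n-1,n}$. It follows first that $a_n=\sqrt n+O(\eps n^C)$, and then that
$$
a_n=\sqrt n-\frac\eps2U'(b+b^*)_{n-1,n}+O(\eps^2n^C).
$$
Thus the first order term of $\partial$ is the strictly upper triangular part of $U'(b+b^*)$, with its first superdiagonal halved. Since $H_n(b+b^*)=\sum_i\binom ni(b^*)^ib^{n-i}$ and $c_4=0$, this term equals $c_2b/2+Y$ with $Y$ as stated. It remains to divide by $\varsigma_\eps:=\partial_{0,1}=1+\eps c_2/2+O(\eps^2)$.
\end{proof}

Finite products of the $\pi_n(\fr_x)$ and of normalized Hermite polynomials of the $\fp_x$ form an orthonormal basis of $\cH:=L^2(\mu_\eps)$. We read the degrees as occupation numbers. This identifies $\cH$ with the bosonic Fock space over $\ell^2(\I)$, whose vacuum is the constant $\mathbf 1$. Let $\cH_n$ be the subspace with at most $n$ particles, and let $\Pi_n$ be the projection onto it. Scalar products are antilinear in the first argument.

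We write $b_j$, $j\in\I$, for the annihilation operators, $b^*(\xi):=\sum_j\xi_jb_j^*$, and $d\Gamma$ for the second quantization of a one-particle operator. Put
$$
b_x:=b_{(x,r)},\qquad d_x:=\theta b_{(x-1,p)}-b_{(x,p)},\qquad\text{so that }\ d_x^*=-b^*(\sD\mathsf e_x).
$$
With $\partial_x:=\partial/\partial\fr_x$ we have $V'_\eps(\fr_x)=\partial_x+\partial_x^*$, and similarly for the momenta. So the generator of \eqref{chain} acts on local polynomials as $\sum_x(\partial_x^*d_x-d_x^*\partial_x)$. By Lemma \ref{derivative} it equals $\varsigma_\eps L$, where
\begin{equation}\label{gen}
L=L_0+\eps(A_+-A_+^*)+\eps A_1+\eps^2A'
\end{equation}
and
\begin{align*}
L_0&:=d\Gamma(\sD), & A_1&:=\sum_{i,i'}y_{i,i'}\sum_x\big((b_x^*)^{i'}b_x^id_x-\text{adjoint}\big),\\
A_+&:=\sum_sy_s\sum_x(b_x^*)^sd_x, & A'&:=\sum_x\big(Y_x'^*d_x-d_x^*Y'_x\big).
\end{align*}
Each of these operators maps $\cH_n$ to $\cH_{n+q}$ with norm at most $Cn^C$.

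The variables $\fr_x$ and $\fr_x^2-\E\fr_x^2$ are multiples of $\pi_1$ and $\pi_2$, with coefficients that differ from the Gaussian ones by $O(\eps)$. Since also $|\hat{\mathfrak m}|=1$, the observable $\cW_h(0,J)$ is a two-particle vector with
\begin{equation}\label{norm}
\|\cW_h(0,J)\|^2=(1+O(\eps))\,h\sum_{x,x'}\Big|\check J\Big(\frac{h(x+x')}2,x-x'\Big)\Big|^2 .
\end{equation}
The right hand side tends to $\|J\|_{L^2}^2$ as $\eps,h\to0$. For $h\le1$ it is bounded by the square of a Schwartz seminorm of $J$.

\section{Convergence of the Wigner transform}

In this section we prove Theorem \ref{kinetic}, assuming two estimates whose proofs are postponed. Fix $z\ge2$ and put
$$
\la:=z\eps^2,\qquad \ell:=\log\frac1\eps,\qquad m:=[\ell^{1/2}],\qquad n_*:=q(m+2),\qquad \Lambda:=e^{\ell^{1/4}}.
$$
All estimates are meant for sufficiently small $\eps$. In bounds of the form $\ell^C$ the exponent depends only on $\theta$ and $U$, and in particular not on $z$. We write $X\lesssim X'$ if $X\le\Lambda^CX'$ with $C$ independent of $\eps$. Thus powers of $\ell$ and $n_*$ are $\lesssim1$, while $\Lambda^{Cm}=\eps^{-o(1)}$.

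\subsection{The resolvent of the true dynamics}

For $F\in\cH$ let $F(t)$ be its value on the configuration at time $t$. Given $f\in\cH_2$ with $\|f\|\le1$, define $u\in\cH$ by
\begin{equation}\label{u}
\langle u,F\rangle=\eps^2\int_0^\infty e^{-\la t}\,\E\big[\overline{f(0)}\,F(t/\varsigma_\eps)\big]dt,\qquad F\in\cH .
\end{equation}
Then $\|u\|\le1$. Integration by parts gives
\begin{equation}\label{weak}
\langle u,(\la-L)F\rangle=\eps^2\langle f,F\rangle
\end{equation}
for local polynomials $F$, and by continuity for all $F\in\bigcup_n\cH_n$.

We introduce the norm
$$
\|\varphi\|_*^2:=\|\varphi\|^2+\eps^{-2}\langle\varphi,|L_0|\varphi\rangle .
$$
For $\bj=(j_1,\dots,j_a)\in\I^a$ we define the contact operator
$$
C^\bj\varphi:=\big(b_{x+j_1}\cdots b_{x+j_a}\varphi\big)_{x\in\Z}\in\ell^2(\Z;\cH).
$$
It will be estimated in terms of the exponents
$$
\beta_0=\beta_1=\beta_2:=1,\qquad \beta_3:=\tfrac12,\qquad \beta_a:=0\quad(a\ge4).
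$$

\begin{thm}\label{apriori}
For $\varphi\in\cH_{n_*}$ and $\bj\in\I^a$, $1\le a\le q$,
\begin{equation}\label{contact}
\|C^\bj\varphi\|\le\ell^C\eps^{1-\beta_a}\|\varphi\|_*,\qquad
\Big(\sum_x\|b_xd_x\varphi\|^2\Big)^{1/2}\le\ell^C\eps^{1/8}\|\varphi\|_* .
\end{equation}
Moreover,
\begin{equation}\label{ubound}
\|\Pi_{n_*}u\|_*\le\ell^C .
\end{equation}
\end{thm}

The proof is given in Section \ref{sec-apriori}. From \eqref{contact} we get
\begin{equation}\label{Aplus}
|\langle\varphi,A_+w\rangle|\le\ell^C\eps\|\varphi\|_*\|w\|,\qquad \varphi,w\in\cH_{n_*}.
\end{equation}

\subsection{An approximate solution}

For a smooth $2\times2$ matrix symbol $\bJ(y,k)$, compactly supported in $y$, let
$$
\cF_\eps(\bJ):=\frac\eps2\sum_{x,x'}\sum_{\iota,\iota'\in\{r,p\}}
\check\bJ_{\iota\iota'}\Big(\frac{\eps^2(x+x')}2,x-x'\Big)b^*_{(x,\iota)}b^*_{(x',\iota')}\mathbf 1 .
$$
This vector depends only on the symmetrized symbol $\frac12(\bJ(y,k)+\bJ(y,-k)^T)$. We call a symbol diagonal, or off-diagonal, with reference to the eigenbasis of $\sD(k)$. By Taylor's formula,
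\begin{equation}\label{taylor}
L_0\cF_\eps(\bJ)=\cF_\eps([\sD,\bJ])+\frac{\eps^2}{2i}\cF_\eps\big(\sD'\partial_y\bJ+\partial_y\bJ\,\sD'\big)+O(\eps^4).
\end{equation}

Let $\cS_0$ consist of the complex valued functions in $C_c^\infty(\R\times(\T\setminus\{0\}))$. Viewed as a multiplier on $\K$, a function $J\in\cS_0$ is a smooth diagonal symbol. The row vector $(\hat{\mathfrak m}(k),i)$ is a left eigenvector of $\sD(k)$ with eigenvalue $i\om(k)$, and therefore
\begin{equation}\label{WF}
\|\cW_{\eps^2}(0,J)-\cF_\eps(J)\|\to0 .
\end{equation}

Define the multipliers
\begin{equation}\label{g}
g_t(\ka):=\frac{\Om(\ka)^2}2\sum_s\frac{c_{s+1}^2}{s!}\sum_xG_t(x)^s\,\overline{E_{x,t}(\ka)},\qquad
g:=\int_0^\infty e^{-t/\Lambda}g_t\,dt .
\end{equation}
By \eqref{43}, $g$ is bounded uniformly in $\eps$. As a function of $t$, $g_t(\ka)$ is the Fourier transform of a positive measure, so ${\rm Re}\,g\ge0$. Put
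$$
\bg:=d\Gamma(g),\qquad \bR:=(\la-L_0+\eps^2\bg)^{-1},\qquad B:=A_+^*\bR A_+ .
$$
For a fixed $J\in\cS_0$ let
\begin{equation}\label{vj}
v_0:=\cF_\eps(J),\qquad v_{j+1}:=\eps\bR A_+v_j,\qquad v:=\sum_{j=0}^mv_j .
\end{equation}
The vector $v_j$ has at most $2+(q-2)j$ particles, and at least six if $j\ge1$.

On $\cH_{n_*}$ the multiplier $(\eps^2+|L_0|)\bR$ is bounded by $Cn_*$. Together with \eqref{Aplus} and \eqref{taylor} this gives
\begin{equation}\label{crude}
\|v_{j+1}\|_*\le\ell^C\|v_j\|,\qquad\text{and hence}\qquad \max_{j\le m}\|v_j\|_*\le\eps^{-o(1)}.
\end{equation}

Since $d_y$ selects the $r$-component of $\sD\xi$, and $\sD^*(1+\sQ)\sD=\om^2(1-\sQ)$, we have the identity
\begin{equation}\label{loss}
\sum_s\frac{c_{s+1}^2}{s!}\sum_{x,y}G_t(x-y)^sd_x^*e^{tL_0}d_y=d\Gamma\big((1-\sQ)g_t\big)e^{tL_0}.
\end{equation}
On two-particle vectors let $B_0(t)$ be the sum of the operator \eqref{loss} and of
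\begin{equation}\label{gain}
\sum_s\frac{s\,c_{s+1}^2}{s!}\sum_{x,y}G_t(x-y)^{s-1}d_x^*\,b^*(e^{t\sD}\mathsf e_y)\,b_xe^{tL_0}d_y .
\end{equation}
By the Cauchy--Schwarz inequality, $\|B_0(t)\|$ obeys the bound \eqref{43}. So $B_0:=\int_0^\infty B_0(t)dt$ converges in norm. It does not depend on $\eps$.

\begin{thm}\label{replace}
Uniformly in $1\le j\le m$, $\bj\in\I^3$ and $\varphi\in\cH_{n_*}$,
\begin{align}
\|C^\bj v_j\|&\le\eps^{2/3-o(1)},\label{triple}\\
|\langle\varphi,(B-\bg)v_j\rangle|&\le\eps^{1/100}\|\varphi\|_*+\Lambda^{-1/5}\|\varphi\|\,\|v_j\|,\label{repl}\\
|\langle\varphi,(B-B_0)v_0\rangle|&\le\eps^{1/100}\|\varphi\|_* .\label{repl0}
\end{align}
\end{thm}

The proof is given in Section \ref{sec-replace}.

\subsection{Proof of Theorem \ref{kinetic}}

\subsubsection{The flux identity}
Take the real part of the scalar product of $(\la-L_0+\eps^2\bg)v_{j+1}=\eps A_+v_j$ with $v_{j+1}$. Since $A_+^*v_{j+1}=\eps Bv_j$, we obtain
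$$
z\|v_{j+1}\|^2+{\rm Re}\langle v_{j+1},\bg v_{j+1}\rangle={\rm Re}\langle v_j,Bv_j\rangle .
$$
For $j\ge1$ put $\Phi_j:={\rm Re}\langle v_j,\bg v_j\rangle+\Lambda^{-1/5}\|v_j\|^2$. Then $0\le\Phi_j\le C_1j\|v_j\|^2$, where $C_1$ depends only on $\theta$ and $U$. By \eqref{repl} and \eqref{crude},
$$
(z-1)\|v_{j+1}\|^2+\Phi_{j+1}\le\Phi_j+\eps^{1/200},\qquad 1\le j<m .
$$
In particular,
$$
\Big(1+\frac{z-1}{C_1(j+1)}\Big)\Phi_{j+1}\le\Phi_j+\eps^{1/200}.
$$
We iterate, starting from $\Phi_1\le\ell^C$, and conclude that
\begin{equation}\label{tail}
\max_{j\le m}\|v_j\|\le\ell^C,\qquad \|v_m\|^2\le\ell^Cm^{-(z-1)/C_1}+m\eps^{1/200}.
\end{equation}

\subsubsection{Reduction to two particles}
From \eqref{gen}, \eqref{vj} and $A_+^*v_0=0$ we get
\begin{align}
(\la-L)v={}&(\la-L_0+\eps^2B)v_0+\eps^2\sum_{j=1}^{m-1}(B-\bg)v_j\label{residual}\\
&-(\eps A_++\eps^2\bg)v_m-(\eps A_1+\eps^2A')v .\nonumber
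\end{align}
We pair this with $u$, and show that the last three terms are $o(\eps^2)$ if $z$ is large. For the sum over $j$ this follows from \eqref{ubound}, \eqref{repl} and \eqref{tail}. By \eqref{ubound} and \eqref{Aplus}, the term with $v_m$ is at most $\eps^2\ell^C\|v_m\|$. Since $m=[\ell^{1/2}]$, estimate \eqref{tail} shows that it is $o(\eps^2)$ for all $z$ larger than some $z_0$.

The expression $\langle u,A_1v_j\rangle$ is a finite combination of the sums
$$
\sum_x\langle b_x^{i'}\varphi,b_x^id_x\varphi'\rangle
$$
and their conjugates, where $\varphi,\varphi'$ are $\Pi_{n_*}u$ and $v_j$ in either order. If $i'\ge4$, the two bounds of \eqref{contact} estimate such a sum by $\eps^{1+1/8-o(1)}$. Otherwise $(i,i')=(2,3)$, and both factors are triple contacts. That of $u$ is at most $\eps^{1/2-o(1)}$ by \eqref{contact}. That of $v_j$ is at most $\eps^{2/3-o(1)}$ by \eqref{triple}, and it vanishes for $j=0$. The product is at most $\eps^{1+1/6-o(1)}$.

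Finally, Lemma \ref{derivative} allows us to write $Y'=y'b^*b^2+Y''$, where $y'$ is bounded and $Y''$ vanishes on $\pi_0,\pi_1,\pi_2$. Then $\|Y''_x\varphi\|\lesssim\|b_x^3\varphi\|$ on $\cH_{n_*}$, and $\langle b_x^*b_x^2\varphi,d_x\varphi'\rangle=\langle b_x^2\varphi,b_xd_x\varphi'\rangle$. So \eqref{contact} gives $|\langle u,A'v_j\rangle|\le\eps^{1/8-o(1)}$.

Note that $\langle f,v\rangle=\langle f,v_0\rangle$. Combining \eqref{weak}, \eqref{repl0} and \eqref{residual}, we find that for $z>z_0$
\begin{equation}\label{two}
\langle u,(z-\eps^{-2}L_0+B_0)\cF_\eps(J)\rangle-\langle f,\cF_\eps(J)\rangle\to0 .
\end{equation}

\subsubsection{Identification of the limit}
Take $f=\cF_\eps(J')$ with $J'\in\cS_0$, $\|J'\|_{L^2}<1$. Along a subsequence, $\langle u,\cF_\eps(\bJ)\rangle$ converges for all symbols $\bJ$ to a functional that is bounded in the $L^2$ norm. By \eqref{ubound}, $\|L_0\Pi_2u\|\to0$. In view of \eqref{taylor}, the functional vanishes on the commutators $[\sD,\bJ]$. These are dense among the off-diagonal symbols, because $\Om\ne0$ almost everywhere. Hence the functional is the scalar product of some $\widehat W\in L^2(\R\times\T)$ with the symmetrized diagonal part of $\bJ$.

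By \eqref{taylor} we get $\eps^{-2}\langle u,L_0\cF_\eps(J)\rangle\to\langle\widehat W,\om'\partial_yJ\rangle$.

For a fixed $t$ the operator $B_0(t)$ commutes with translations and has a rapidly decaying kernel. Up to $o(1)$, it therefore acts on $\cF_\eps(J)$ as it does on a symbol independent of $y$. We compute this action, writing $\chi:=\Om J$.

In \eqref{loss} the factor $e^{tL_0}$ leaves $J$ unchanged, and the term with $\sQ$ is off-diagonal. The remaining term gives the symbol $2g_tJ$.

In \eqref{gain} the operator $d_y$ produces the one-particle vector $-2J\sD\mathsf e_y$. Then $b_xe^{tL_0}$ turns it into the number $-2i\chi_t(x-y)$. The two creation operators produce the symbol $-\sD\frac{1+\sQ}2\hat He^{-t\sD}$, where $H:=-2iG_t^{s-1}\chi_t$. Its diagonal part is
$$
-\Om\sum_xG_t(x)^{s-1}\chi_t(x)\overline{E_{x,t}} .
$$

In both expressions the change $\ka\mapsto-\ka$ has the same effect as $t\mapsto-t$. So symmetrization replaces $\int_0^\infty dt$ by $\frac12\int_\R dt$, and the total is $\Om(\rho-K)\chi=-\cL J$. The limit in $\eps$ commutes with the time integral by \eqref{43}.

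Let $\cB:=\om'\partial_y+\cL$. We have shown that \eqref{two} becomes
$$
\langle\widehat W,(z-\cB)J\rangle=\langle J',J\rangle,\qquad J\in\cS_0 .
$$
The operator $\cB$ generates a contraction semigroup on $L^2(\R\times\T)$. It has $\cS_0$ as a core, because $\cL$ is bounded. Thus $\widehat W$ is unique, and along the full sequence
\begin{equation}\label{laplace}
\langle u,\cF_\eps(J)\rangle\to\langle J',(z-\cB)^{-1}J\rangle,\qquad z>z_0 .
\end{equation}

Take $J=J'$. By \eqref{u}, the left hand side of \eqref{laplace} is the Laplace transform of the positive definite function $t\mapsto\E[\overline{f(0)}f(t/(\varsigma_\eps\eps^2))]$. Therefore every vague limit of the corresponding spectral measures has the same Stieltjes transform as the spectral measure of $t\mapsto\langle J,e^{t\cB}J\rangle$, extended to $t<0$ by conjugation. The total masses converge too, so the measures converge weakly. Their Fourier transforms then converge locally uniformly in $t$, and the factor $\varsigma_\eps$ can be dropped. Polarization, \eqref{WF}, and approximation with the help of \eqref{norm} complete the proof. \qed

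\section{Proof of Theorem \ref{apriori}}\label{sec-apriori}

\subsection{Estimates of the contact operators}

\begin{lm}\label{kato}
Let $n\ge2$, $\varphi\in\cH_n$, $\bj\in\I^a$ with $1\le a\le q$, and $\eta\ge\eps^2$. Then
\begin{equation}\label{eta}
\|C^\bj\varphi\|^2\le(n\ell)^C\eta^{-\beta_a}\langle\varphi,(\eta+|L_0|)\varphi\rangle .
\end{equation}
\end{lm}

\begin{proof}
We claim that for $1\le T\le\eps^{-2}$
\begin{equation}\label{smooth}
\int_0^T\|C^\bj e^{tL_0}\varphi\|^2dt\le(n\ell)^CT^{\beta_a}\|\varphi\|^2 .
\end{equation}
For $a=1$ this is trivial. For $a\ge2$ we may fix the coordinates of all but $a$ particles, at the cost of a factor $n^a$. It then suffices to bound the map
$$
\xi\mapsto\big((e^{t\sD})^{\otimes a}\xi\big)(x+j_1,\dots,x+j_a)
$$
from $\ell^2(\I^a)$ to $L^2([0,T];\ell^2(\Z))$. Its product with its adjoint has a kernel bounded by $\cG_{t-t'}(x-x')^a$. By Schur's test, its squared norm is at most $\int_{-T}^T\|\cG_t\|_a^adt$. Now \eqref{smooth} follows from Lemma \ref{disp} and the inequality $\|\cG_t\|_3^3\le\|\cG_t\|_2\|\cG_t\|_4^2$.

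Suppose that $\varphi$ lies in the spectral subspace $|L_0|\le1/T$. Then $\varphi=T^{-1}\int_0^Te^{tL_0}\varphi'dt$ with $\|\varphi'\|\le2\|\varphi\|$. By \eqref{smooth},
$$
\|C^\bj\varphi\|^2\le(n\ell)^CT^{\beta_a-1}\|\varphi\|^2 .
$$
If $\eta\le1$, we split a general $\varphi$ into its part with $|L_0|\le\eta$, $O(\ell)$ dyadic parts with $\eta<|L_0|\le1$, and a part with $|L_0|>1$. The last one is estimated by $\|C^\bj\varphi\|^2\le n^a\|\varphi\|^2$, and summation gives \eqref{eta}. If $\eta>1$, this trivial bound is enough.
\end{proof}

The choice $\eta=\eps^2$ gives the first bound of \eqref{contact}. For the second one, note that on a symmetric two-particle function $b_xd_x$ acts as integration against a constant multiple of $(\Om_1+\Om_2)e^{i(k_1+k_2)x}$, where $\Om_i=\Om(\ka_i)$. We claim that, uniformly in $k$, $E\in\R$ and the signs,
\begin{equation}\label{sublevel}
\int_{k_1+k_2=k}|\Om_1+\Om_2|^2\,\mathbf 1\big[|\Om_1+\Om_2-E|\le\eps\big]\,dk_1\le C\eps^{1/4}.
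\end{equation}
We may assume that $\eps^{1/2}\le|E|\le5$, the other cases being obvious. Put $k_{1,2}=k/2\pm y$. On the domain of integration the product
$$
\prod_{\pm,\pm}\big(E\pm\om(k_1)\pm\om(k_2)\big)={\rm const}+8\theta E^2\cos\frac k2\cos y-8\theta^2\sin^2\frac k2\cos2y
$$
is $O(\eps)$. This is a trigonometric polynomial in $y$ of degree two, and one of its coefficients has modulus at least $cE^2$. Lagrange interpolation at five well separated points of the domain shows that the domain has measure at most $C(\eps/E^2)^{1/4}$. Since the integrand is at most $4E^2$, we obtain \eqref{sublevel}.

Now let $\varphi\in\cH_{n_*}$. For its part with $|L_0|\le\eps$ we fix the modes of all but two particles, and use Parseval's identity, the Cauchy--Schwarz inequality and \eqref{sublevel}. This gives the bound $Cn_*\eps^{1/8}\|\varphi\|$. The remaining part of $\varphi$ has norm at most $\eps^{1/2}\|\varphi\|_*$. Thus \eqref{contact} is proved.

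\subsection{Proof of \eqref{ubound}}

Put $X_n:=\|\Pi_nu\|_*$ for $n\ge2$. Trivially $X_n\le C\sqrt n/\eps$. Let $\gamma\ge1$, and let $\varphi$ be the part of $\Pi_nu$ in the spectral subspace $|L_0|>\gamma\eps^2$. The norm $\|\cdot\|_*$ of the other part is at most $(1+\gamma)^{1/2}$.

We use \eqref{weak} with $F:={\rm sgn}(-iL_0)\varphi$. Then $\|F\|_*=\|\varphi\|_*$ and
$$
|\langle u,(\la-L_0)F\rangle|\ge\langle\varphi,|L_0|\varphi\rangle\ge\tfrac12\eps^2\|\varphi\|_*^2 .
$$
The terms $\eps^2\langle f,F\rangle$ and $\eps^2\langle u,A'F\rangle$ are at most $Cn^C\eps^2\|\varphi\|_*$.

The terms of order $\eps$ in \eqref{gen} contribute a finite combination of
$$
\eps\langle C^{\bj'}\Pi_{n+q}u,C^\bj F\rangle,\qquad \bj\in\I^a,\quad\bj'\in\I^{a'},\quad a,a'\ge1,\quad a+a'\ge6 .
$$
For such $a,a'$ we have $\beta_a+\beta_{a'}\le1$. By Lemma \ref{kato} with $\eta=\gamma\eps^2$,
$$
\|C^\bj F\|\le(n\ell)^C\gamma^{-\beta_a/2}\eps^{1-\beta_a}\|\varphi\|_* .
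$$
If $a\ge4$, we estimate the other factor using only $\|u\|\le1$, and get $(n\ell)^C\eps^2\|\varphi\|_*$. If $a\le3$, then $\beta_a\ge1/2$. We estimate the other factor by Lemma \ref{kato} with $\eta=\eps^2$, and get $(n\ell)^C\eps^2\gamma^{-1/4}X_{n+q}\|\varphi\|_*$. Altogether,
$$
X_n\le(n\ell)^C\big(\gamma^{1/2}+\gamma^{-1/4}X_{n+q}\big).
$$
The choice $\gamma=(1+X_{n+q})^{4/3}$ yields
$$
\log(1+X_n)\le C\log(n\ell)+\tfrac23\log(1+X_{n+q}),\qquad n\ge2 .
$$
We iterate this inequality at a fixed $\eps$. By the trivial bound, $(2/3)^i\log(1+X_{n+iq})\to0$ as $i\to\infty$. Hence $X_n\le(n\ell)^C$, with a larger $C$, and \eqref{ubound} follows. \qed

\section{Proof of Theorem \ref{replace}}\label{sec-replace}

All vectors in this section belong to $\cH_{n_*}$.

\subsection{The damped dynamics}

Let $S_t:=e^{t\sD-\eps^2tg}$ and $\bS_t:=e^{tL_0-\eps^2t\bg}$. These are contractions, and $\bR=\int_0^\infty e^{-\la t}\bS_tdt$. Put $t_*:=\eps^{-2}\ell^2$.

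Viewed as a matrix function of $k$, the multiplier $g_t$ is a scalar multiple of $e^{-t\sD(k)}$. By Lemma \ref{disp} its $k$-derivative is $O(\langle t\rangle)$, so that of $g$ is $O(\Lambda^2)$. For $t\le t_*$ the matrix $e^{-\eps^2tg}$ is therefore a contraction with derivative $\lesssim1$, and its convolution kernel has $\ell^1$ norm $\lesssim1$. Consequently, the largest modulus $\tilde\cG_t(x)$ of the entries of $S_t$ between $x$ and $0$ satisfies
\begin{equation}\label{damped}
\|\tilde\cG_t\|_1\lesssim\langle t\rangle,\qquad \|\tilde\cG_t\|_2\lesssim1,\qquad
\|\tilde\cG_t\|_4\lesssim\langle t\rangle^{-1/4},\qquad \|\tilde\cG_t\|_\infty\lesssim\langle t\rangle^{-1/3}.
\end{equation}
For $t,t'\le t_*$ the same bounds hold for $S_tS_{t'}^*$, with $t-t'$ in place of $t$.

Define $b_j^t:=\sum_{j'}S_t(j,j')b_{j'}$, and let $C^\bj_t$ be the contact operator formed with the $b_j^t$. Then
$$
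b_j^t\bS_{t'}=\bS_{t'}b_j^{t+t'},\qquad [b_j^t,b_{j'}^*]=S_t(j,j').
$$
Let $T\ge1$, and let $\Delta\subset[0,t_*]$ be an interval of length at most $T$. The proof of \eqref{smooth} applies both to $S_t$ and to $S_t^*$. It gives the first of the following estimates and, by duality, the second. For $a\ge1$,
\begin{align}
\int_\Delta\|C_t^\bj w\|^2dt&\lesssim T^{\beta_a}\|w\|^2,\label{K1}\\
\Big\|\int_\Delta\sum_y\bS_t(b_y^*)^aF_t(y)\,dt\Big\|^2&\lesssim T^{\beta_a}\int_\Delta\sum_y\|F_t(y)\|^2dt .\label{K2}
\end{align}

\subsection{Estimates of recollisions}

We measure the possibility of future encounters between the particles of $w$ by
$$
\cR_a(w):=\sup_{t\ge0}\sup_{\bj\in\I^a}e^{-\la t}\|C_t^\bj w\|,\qquad a=2,3,
$$
and
$$
\cR_5(w)^2:=\int_0^\infty e^{-2\la t}\sum_x\|(b_x^t)^5w\|^2dt .
$$

\begin{lm}\label{recoll}
Uniformly in $1\le j\le m$,
$$
\cR_2(v_j)\le\eps^{1/2-o(1)},\qquad \cR_3(v_j)\le\eps^{2/3-o(1)},\qquad \cR_5(v_j)\le\eps^{1/3-o(1)}.
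$$
\end{lm}

\begin{proof}
Let $\bj\in\I^a$, and let $x_i\in\Z$ be the position of $j_i$. We start from
$$
e^{-\la t}C_t^\bj\bR A_+w=\int_t^\infty e^{-\la t'}\bS_{t'-t}C_{t'}^\bj A_+w\,dt'
$$
and commute the $a$ annihilation operators through the factor $(b_y^*)^s$ of $A_+$. The result is a sum over $s$ and over the sets $I\subset\{1,\dots,a\}$ of contracted indices, where $c:=|I|\le s$. The corresponding term has the coefficient $y_ss!/(s-c)!$, and its value at $x$ is
\begin{equation}\label{Z}
\int e^{-\la t'}\sum_y\prod_{i\in I}S_{t'}\big(x+j_i,(y,r)\big)\,\bS_{t'-t}(b_y^*)^{s-c}\prod_{i\notin I}b^{t'}_{x+j_i}\,d_yw\,dt' .
\end{equation}
The times $t'>t_*$ contribute at most $\ell^C\la^{-1}e^{-\la\max(t,t_*)}\|w\|$. Since $e^{-\la t_*}\le e^{-\ell^2}$, they are negligible in everything that follows.

For $T=1,2,4,\dots$ let $Z$ be the part of \eqref{Z} that comes from
$$
t'\in\Delta_T:=[T-1,2T-1)\cap[t,t_*].
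$$
There are $O(\ell)$ nonempty intervals $\Delta_T$. We claim that
\begin{equation}\label{Zbound}
\|Z\|^2\lesssim T^{\beta_{s-c}}\int_{\Delta_T}e^{-2\la t'}\sum_{x,y}\prod_{i\in I'}\tilde\cG_{t'}(x+x_i-y)^2
\Big\|\prod_{i\notin I}b_{x+j_i}^{t'}\,d_yw\Big\|^2dt'.
\end{equation}
Here $I':=I$ if $c<s$, and the claim is then \eqref{K2}. If $c=s$, we obtain $I'$ by removing one index from $I$. The claim then follows from the Cauchy--Schwarz inequality in $(t',y)$, with the removed factor estimated in $\ell^2$. The number $c':=|I'|$ equals $c$ if $c\le4$, and it is at least $4$ otherwise.

If $c<a$, we bound the factors $\tilde\cG$ by their supremum and use $\sum_y\|d_y\varphi\|^2\lesssim\|\varphi\|^2$. Denoting by $\bj'$ the uncontracted part of $\bj$, we get from \eqref{damped} and \eqref{K1}
\begin{align}
\|Z\|&\lesssim T^{\beta_{s-c}/2-c'/3}\Big(\int_{\Delta_T}e^{-2\la t'}\|C_{t'}^{\bj'}w\|^2dt'\Big)^{1/2}\label{Z1}\\
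&\lesssim T^{(\beta_{s-c}+\beta_{a-c})/2-c'/3}\|w\| .\nonumber
\end{align}
If $c=a\ge2$, we sum over $x$ with the help of H\"older's inequality and of $\|\tilde\cG_{t'}\|_{2c'}^{2c'}\lesssim T^{-1-2(c'-2)/3}$. This gives
\begin{equation}\label{Z2}
\|Z\|\lesssim T^{\beta_{s-c}/2-(c'-2)/3}\|w\| .
\end{equation}

Since $s\ge5$, estimates \eqref{Z1} and \eqref{Z2} yield the following bounds for $\|Z\|$. In the last row all $j_i$ equal $(0,r)$. The entries that contain $\cR$ come from the first line of \eqref{Z1}.
\begin{equation}\label{table}
\begin{array}{c|ccccc}
 & c=0 & c=1 & c=2 & c=3 & c\ge4\\ \hline
a=2 & T^{\frac12}\cR_2(w) & T^{\frac16}\|w\| & T^{\frac14}\|w\| & & \\[2pt]
a=3 & T^{\frac12}\cR_3(w) & T^{\frac16}\|w\| & T^{\frac1{12}}\|w\| & T^{\frac16}\|w\| & \\[2pt]
a\ge5 & \cR_5(w) & T^{-\frac13}\|w\| & T^{-\frac16}\|w\| & \cR_2(w) & T^{-\frac16}\|w\|
\end{array}
\end{equation}
We take $w=v_j$, multiply by $\eps$, and sum over $T$, recalling that $T\lesssim\eps^{-2}$. For $a=5$ only $T\ge c\langle t\rangle$ occur, and we also take the $L^2$ norm over $t\in[0,t_*]$. The result is
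\begin{align*}
\cR_2(v_{j+1})&\lesssim\cR_2(v_j)+\eps^{1/2}\|v_j\|,\\
\cR_3(v_{j+1})&\lesssim\cR_3(v_j)+\eps^{2/3}\|v_j\|,\\
\cR_5(v_{j+1})&\lesssim\cR_5(v_j)+\cR_2(v_j)+\eps^{1/3}\|v_j\| .
\end{align*}

The vector $d_yv_0$ has only one particle, so for $w=v_0$ the term \eqref{Z} vanishes whenever $a-c\ge2$. This applies to every entry of \eqref{table} that contains $\cR$. Hence for $j=0$ the functionals on the right hand sides may be replaced by zero. The lemma now follows by induction from \eqref{crude}, since $\Lambda^{Cm}=\eps^{-o(1)}$.
\end{proof}

The bound for $\cR_3$ contains \eqref{triple}.

\subsection{Proof of \eqref{repl} and \eqref{repl0}}

Let $w=v_j$, $0\le j\le m$. We have
$$
\langle\varphi,Bw\rangle=\sum_ay_a\sum_x\langle d_x\varphi,b_x^a\bR A_+w\rangle,
$$
where $a$ has the same range as $s$. We expand the right hand side as in \eqref{Z}, with $t=0$. Let $T_0$ be the largest power of two not exceeding $\eps^{-1/10}$, and put $\tau:=2T_0-1$. Three groups of terms are negligible.

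\emph{(i) Terms with $c=0$ or $T>T_0$.} By the last row of \eqref{table} and Lemma \ref{recoll}, their sum is at most $\eps^{1/60-o(1)}\|\varphi\|$. For $j=0$ we again use that the entries containing $\cR$ vanish.

\emph{(ii) Terms with $T\le T_0$, $1\le c<a$ and $j\ge1$.} At least one operator $b_x^{t'}$ acts on $d_yw$. We expand it in the $b_{j'}$ and use the $\ell^1$ bound of \eqref{damped}. For each fixed $x-y$ this gives $\sum_y\|b_x^{t'}d_yw\|^2\lesssim T^2\cR_2(w)^2$. One factor $\tilde\cG^2$ in \eqref{Zbound} makes the sum over $x-y$ converge. So $\|Z\|\lesssim T^2\cR_2(w)\le\eps^{3/10-o(1)}$. For $j=0$ the terms with $c\le a-2$ vanish.

\emph{(iii) Terms with $T\le T_0$, $c\ge a-1$ and $s>a$.} Here $s-c\ge2$, because $s$ and $a$ are odd. We move two of the creation operators onto $d_x\varphi$. For each fixed $x-y$, estimates \eqref{damped} and \eqref{contact} give
$$
\Big(\sum_y\|b_y^2\bS_{t'}^*d_x\varphi\|^2\Big)^{1/2}\lesssim T^2\sup_{\bj\in\I^3}\|C^\bj\varphi\|\lesssim T^2\eps^{1/2}\|\varphi\|_* .
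$$
The other factor has $\ell^2$ norm $\lesssim\|w\|$ in $y$, and $\|\tilde\cG_{t'}\|_c^c\lesssim1$. After integration in $t'$ these terms are at most $\eps^{1/5-o(1)}\|\varphi\|_*$.

What remains are the terms with $t'\le\tau$ and $s=a$, for which either $c=s$, or $j=0$ and $c=s-1$. Their coefficients are $y_s^2s!=c_{s+1}^2/s!$ and $sc_{s+1}^2/s!$, respectively. In them we replace $S_{t'}$, $\bS_{t'}$ and $e^{-\la t'}$ by $e^{t'\sD}$, $e^{t'L_0}$ and $1$, with an error $\lesssim\eps^2\tau^2\|\varphi\|\|w\|$. For $j=0$ we obtain $\int_0^\tau\langle\varphi,B_0(t')v_0\rangle dt'$, and \eqref{repl0} follows from \eqref{43}.

For $j\ge1$ we obtain the integral of \eqref{loss} over $[0,\tau]$. Note that $\|L_0\varphi\|\lesssim\eps\|\varphi\|_*$ on $\cH_{n_*}$. So we may replace $e^{t'L_0}w$ by $w$, with an error $\lesssim\tau\eps\|\varphi\|\|w\|_*$. We are left with
$$
\langle\varphi,d\Gamma\big((1-\sQ)g^\tau\big)w\rangle,\qquad g^\tau:=\int_0^\tau g_{t'}dt' .
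$$
By \eqref{g} we can write $g^\tau=\sD\tilde g$, where $\tilde g$ is a bounded multiplier on $\K$. Then $\sQ g^\tau=-\frac12[\sD,\sQ\tilde g]$, and
$$
|\langle\varphi,d\Gamma(\sQ g^\tau)w\rangle|=\tfrac12|\langle\varphi,[L_0,d\Gamma(\sQ\tilde g)]w\rangle|\lesssim\eps\|\varphi\|_*\|w\|_* .
$$
Finally, \eqref{43} gives $\|g^\tau-g\|_\infty\le\Lambda^{-1/4}$. Hence $d\Gamma(g^\tau)-\bg$ has norm at most $n_*\Lambda^{-1/4}\le\Lambda^{-1/5}$ on $\cH_{n_*}$. Together with \eqref{crude} this proves \eqref{repl}. \qed

\section{Proof of Theorem \ref{main}}\label{sec-macro}

\subsection{Collisional invariants}

Call a point of $\K^n$ regular if the numbers $\Om'(\ka_i)$ are not all equal. At such a point the map
$$
\Sigma(\ka_1,\dots,\ka_n):=\Big(\sum_ik_i,\sum_i\Om(\ka_i)\Big)\in\T\times\R
$$
is a submersion. So the image under $\Sigma$ of a smooth nonnegative density, supported near that point and positive there, has a smooth density that is positive at the image point. Appending a pair $\ka,-\ka$ does not change the value of $\Sigma$.

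\begin{lm}\label{gap}
The function $\rho$ is strictly positive. If $\theta>1/3$, there is $c>0$ such that
\begin{equation}\label{gapest}
\langle f,-\cL f\rangle\ge c\inf_{a\in\mathbb C}\int_\T\om^2|f-a|^2dk,\qquad f\in L^2(\T).
\end{equation}
\end{lm}

\begin{proof}
By \eqref{43}, the image of the uniform measure on $\K^s$ under $\Sigma$ has a continuous density. The $s$-th term of \eqref{rho} is a nonnegative multiple of its value at $\Sigma(\ka)$, and a positive multiple for $s=q-1$. This value is positive, since $\Sigma(\ka)$ is the image of the regular point $(\ka,\ka',-\ka',\ka'',-\ka'',\dots)$, where $\Om'(\ka')\ne\Om'(\ka'')$.

The operator $\rho-K$ is nonnegative on the odd functions, and it is a compact perturbation of a strictly positive one. So \eqref{gapest} will follow if its kernel there is spanned by $\Om$. Let $\chi$ be an odd function in the kernel. Since $\mathcal I^q_\eta(1)$ is bounded, \eqref{form} and the Cauchy--Schwarz inequality give
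\begin{equation}\label{inv}
\lim_{\eta\to0+}\mathcal I_\eta^q\Big(\zeta\sum_{i=1}^q\chi(\ka_i)\Big)=0\qquad\text{for every bounded }\zeta .
\end{equation}

On $\K^3$ consider the vector field
$$
\mathcal X:=(\Om_2'-\Om_3')\partial_{k_1}+(\Om_3'-\Om_1')\partial_{k_2}+(\Om_1'-\Om_2')\partial_{k_3}.
$$
It is divergence free, and $\mathcal X\Sigma=0$. Fix a regular point $(\ka_1^0,\ka_2^0,\ka_3^0)$. In \eqref{inv} take
$$
\zeta=(\mathcal X\zeta_1)(\ka_1,\ka_2,\ka_3)\,\zeta_2(\ka_4,\dots,\ka_q),
$$
where $\zeta_1$ is smooth, and $\zeta_2\ge0$ is a smooth bump around $(-\ka_1^0,-\ka_2^0,-\ka_3^0)$ completed by opposite pairs. The terms with $i\ge4$ vanish after integration in $\ka_1,\ka_2,\ka_3$. The others give
$$
\int_{\K^3}\big(\chi(\ka_1)+\chi(\ka_2)+\chi(\ka_3)\big)\,\mathcal X\big(\zeta_1\,\varrho(-\Sigma)\big)=0,
$$
where $\varrho$ is the density of the image of $\zeta_2$. The function $\varrho(-\Sigma)$ is smooth, and it is positive near the chosen point. Hence $\mathcal X(\chi(\ka_1)+\chi(\ka_2)+\chi(\ka_3))=0$, in the sense of distributions, on the set of regular points.

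Test this identity in $\ka_2$ and $\ka_3$ against bumps on whose supports $\Om'_2>\Om_3'$. We find that $\chi'=a_0+a_1\Om'$ on all of $\K$, with constants $a_0,a_1$. Integration over a component of $\K$ gives $a_0=0$. So $\chi-a_1\Om$ is locally constant and odd. If $\theta=1$, then $\K$ is connected and this function vanishes.

If $\theta<1$, then $\chi-a_1\Om=a_2\sigma$ for some constant $a_2$. Since $\theta>1/3$, there is $k\in(0,\pi)$ with $\om(k)=(1+\theta)/2$. The point
$$
(\pi,1),\ (\pi,1),\ (k,-1),\ (-k,-1),\ (k,-1),\ (-k,-1),
$$
completed by opposite pairs, is regular, and it satisfies $\Sigma=0$ and $\sum_i\sigma_i=-2$. Taking for $\zeta$ in \eqref{inv} a bump around this point, we obtain $a_2=0$.
\end{proof}

\subsection{Long time, large scale limit of the kinetic equation}

Write $\langle f\rangle_\T:=\int_\T f\,dk$. In the unpinned case $G_t(x)$ is the Bessel function ${\rm J}_{2x}(2t)$, and we put
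\begin{equation}\label{c1}
\hat c:=\frac1{\sqrt{8\rho(0)}},\qquad \rho(0)=\frac12\sum_s\frac{c_{s+1}^2}{s!}\int_\R\sum_{x\in\Z}{\rm J}_{2x}(2t)^s\,dt .
\end{equation}
In the pinned case Lemma \ref{gap} gives a spectral gap for $\cL$, and we put
\begin{equation}\label{c2}
\hat c:=\langle\om'\phi\rangle_\T,\qquad\text{where}\quad-\cL\phi=\om' .
\end{equation}
Both constants are positive. For $p\in\R$ let $\mathcal A_\delta:=\delta^{-\alpha}(\cL+i\delta p\om')$.

\begin{lm}\label{macro}
For $p\ne0$, $t>0$ and $f_0\in L^2(\T)$ we have
$$
\lim_{\delta\to0+}e^{t\mathcal A_\delta}f_0=e^{-\hat c|p|^\alpha t}\langle f_0\rangle_\T\quad\text{in }L^2(\T).
$$
\end{lm}

\begin{proof}
Let $f=f_\delta$ solve
\begin{equation}\label{res}
(\delta^\alpha-i\delta p\om'-\cL)f=\delta^\alpha .
\end{equation}
We first show that $f\to(1+\hat c|p|^\alpha)^{-1}$ in $L^2(\T)$. Taking the scalar product with $f$ and using Lemma \ref{gap}, we get
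\begin{equation}\label{energy}
\|f\|\le1,\qquad \|\om(f-a)\|\le C\delta^{\alpha/2},
\end{equation}
where $a:=\langle\om^2f\rangle_\T/\langle\om^2\rangle_\T$ is bounded in $\delta$.

\emph{Pinned case.} By \eqref{energy}, $f-a\to0$. Multiply \eqref{res} by $1+i\delta p\phi$ and integrate. The terms of order $\delta$ cancel, and what is left is $(1+\hat cp^2)a=1+o(1)$.

\emph{No pinning.} Let $\nu:=\om^2\rho$. Since $\cL1=0$, equation \eqref{res} reads
$$
(\delta^{3/2}+\nu-i\delta p\om')f=a\nu+\delta^{3/2}+\Om K\Om(f-a).
$$
For $k\in[-\pi,\pi]$ the factor on the left has modulus at least $c(\delta+k^2)$. By \eqref{energy}, the last term thus contributes $O(\delta^{1/4})$ to $f$ in $L^2$, and it follows that $f-a\to0$.

Put $\xi:=i\delta p\om'/(\nu-i\delta p\om')$. Then $1+\xi$ is bounded and tends to $1$ almost everywhere. Multiply \eqref{res} by $1+\xi$ and integrate. Using $i\delta p\om'(1+\xi)=\xi\nu$ we obtain
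$$
\delta^{3/2}\langle(1+\xi)(f-1)\rangle_\T-a\langle\xi\nu\rangle_\T=\int_\K K(\Om\xi)\,\Om(f-a)\,d\ka .
$$
As $|\xi|\le C\delta/(\delta+k^2)$, the functions $\delta^{-3/4}\Om\xi$ are bounded in $L^2$ and tend to zero weakly. The operator $K$ is compact, so by \eqref{energy} the right hand side is $o(\delta^{3/2})$.

Near $k=0$ we have $\nu\sim\rho(0)k^2$ and $|\om'|\to1$. Since $\nu$ is even and $\om'$ is odd, the substitution $k=(\delta|p|)^{1/2}y$ gives
$$
-\delta^{-3/2}\langle\xi\nu\rangle_\T=\int_\T\frac{\delta^{1/2}p^2\om'^2\nu\,dk}{\nu^2+\delta^2p^2\om'^2}
\longrightarrow\frac{|p|^{3/2}}{2\pi}\int_\R\frac{\rho(0)y^2dy}{1+\rho(0)^2y^4}=\hat c|p|^{3/2}.
$$
Therefore $(1+\hat c|p|^{3/2})a=1+o(1)$.

In both cases $f_\delta$ tends to a nonzero constant, and $(\mathcal A_\delta+\hat c|p|^\alpha)f_\delta\to0$. By Duhamel's formula the lemma holds for constant $f_0$, uniformly for bounded $t\ge0$. For a general $f_0$ and a fixed $t'$ we have $e^{t'\delta^\alpha\mathcal A_\delta}f_0\to e^{t'\cL}f_0$. The latter tends to $\langle f_0\rangle_\T$ as $t'\to\infty$, because the kernel of $\cL$ consists of the constants. Since the semigroups are contractions, the lemma follows.
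\end{proof}

\subsection{End of the proof}

Let $J_\delta(y,k):=\delta^{1/2}J(\delta y,k)$, so that $\cW_{\eps^2\delta}(t,J)=\cW_{\eps^2}(t,J_\delta)$. For a fixed $\delta$, Theorem \ref{kinetic} shows that the expectation in \eqref{mainlimit} converges to
\begin{equation}\label{last}
\langle J'_\delta,e^{t\delta^{-\alpha}\cB}J_\delta\rangle .
\end{equation}
The map $\delta\mapsto J_\delta\in\cS$ is continuous. So, by \eqref{norm}, the convergence is uniform in $\delta\in[1/n,1]$ and $t\in[0,n]$, for every $n$. By a diagonal argument there is $\delta_0(\eps)\to0$ such that the difference between the expectation and \eqref{last} tends to zero uniformly in $\delta\in[\delta_0(\eps),1]$ and in bounded $t$, for all $J,J'$ in a countable dense subset of $\cS$. By \eqref{norm} this extends to all $J,J'\in\cS$.

After the Fourier transform in $y$, Lemma \ref{macro} and dominated convergence show that \eqref{last} tends to the right hand side of \eqref{mainlimit} as $\delta\to0$.

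It remains to compare the two fields for $J=J(y)$. The term $\eps U$ contributes $O(\eps)$ to the $L^2$ norm of $\mathcal E_h(0,J)$. Apart from it, $\mathcal E_h(0,J)-\cW_h(0,J)$ is a centered quadratic form in $\fr$. With $J^h_x:=J(hx)$, its variance is at most
$$
Ch\int_{\T^2}|\widehat{J^h}(k-k')|^2\,|\hat{\mathfrak m}(k)-\hat{\mathfrak m}(k')|^2dkdk' .
$$
This tends to zero as $h\to0$, by the continuity of translations in $L^2(\T)$. By stationarity the same comparison holds at every time. \qed

\end{document}
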